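# Necks of positive scalar curvature and surgery at the first singular time of the Ricci flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the singular region of an arbitrary closed Ricci flow of dimension $4\le n\le 7$ can be cut off, at the first singular time, along product necks of positive scalar curvature. The removed piece has positive scalar curvature, and the remaining piece keeps the limit metric on any prescribed compact subset of the regular set. For orientable four-manifolds both pieces can be capped off to closed orbifolds. The proof rests on an estimate valid in all dimensions: for subsolutions of the scalar curvature Schrödinger operator, the high-curvature set of a single time slice has codimension four.

## 1 Introduction

A family of metrics $g(t)$ on a closed connected manifold $M^n$ is a Ricci flow if
$$\partial_t g(t)=-2\,\mathrm{Ric}(g(t)).$$
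Many topological applications of the flow depend on surgery. When a singularity forms, one finds necks that separate it from the rest of the manifold, cuts along them, and discards a piece whose topology is restricted. Perelman [P1, P2] carried this out in dimension three. In higher dimensions it has been done under curvature conditions, such as positive isotropic curvature, for which the singularity models are understood [Ha, CZ, Br].

Without curvature conditions, the basic results are the partial regularity theory of Bamler [Ba1, Ba2] and the theory of Ricci flow limit spaces of Fang and Li [FL1]. They show that the singular set has codimension four in spacetime and codimension two in a time slice. Finer results in dimensions three and four appear in [FL2, Li], and particular conical and cylindrical models are studied in [BC, KO, BL]. A bound on the size of the singular region does not say how it is attached to the regular region, or whether it can be cut off. This paper addresses that question.

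Let $(M^n,g(t))_{t\in[-T,0)}$, $T<\infty$, be a closed Ricci flow with first singular time $0$. Let $\mathcal R_0\subset M$ be the open set of points near which the curvature stays bounded. On $\mathcal R_0$ the metrics converge locally smoothly to a metric $g(0)$. We write $R$ for scalar curvature, $R_-=\max\{-R,0\}$, and
$$V_0=\lim_{t\nearrow0}\mathrm{Vol}(M,g(t)),\qquad R_*=\lim_{t\nearrow 0}\min_M R(\cdot,t)\in(-\infty,\infty].$$
Domains and hypersurfaces below may be empty or disconnected.

**Theorem 1.1 (Surgery).** *Let $4\le n\le7$, let $K\subset\mathcal R_0$ be compact, and let $\epsilon>0$. Then there are a smooth metric $\hat g$ on $M$ and a decomposition $M=N\cup\Omega$ into compact smooth domains meeting along their common boundary $\Sigma$, with the following properties.*

*(a) $K\subset N\subset\mathcal R_0$, and $\hat g=g(0)$ on $K$.*

*(b) Near $\Sigma$, the metric $\hat g$ is the product of a metric on $\Sigma$ with an interval.*

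*(c) $R_{\hat g}>0$ on $\Omega$. In particular, $\Sigma$ has positive scalar curvature.*

*(d) On $M$ we have*
$$R_{\hat g}\ge\min\{R_*,0\}-\epsilon,\qquad \int_M (R_{\hat g})_-^{n/2}\,dV_{\hat g}\le|\min\{R_*,0\}|^{n/2}V_0+\epsilon .$$
*If $R_*>0$, then $R_{\hat g}>0$ on $M$.*

To our knowledge, no surgery theorem was previously available for $n\geq4$ without an assumption on the initial metric or on the type of singularity. In dimension four, the necks can be capped off.

**Corollary 1.2.** *Let $n=4$ and let $M$ be orientable. Then each component of $\Sigma$ is a connected sum of spherical space forms and copies of $S^2\times S^1$. Moreover, $\Sigma=\partial W$ for a compact orbifold $W$ whose components are boundary connected sums of copies of $B^4/\Gamma$ and $B^3\times S^1$, and the following hold.*

*(a) The closed orbifold $\Omega\cup_\Sigma W$ has a metric of positive scalar curvature.*

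*(b) The closed orbifold $N\cup_\Sigma W$ has a metric that equals $g(0)$ on $K$ and satisfies Theorem 1.1(d).*

Theorem 1.1 comes from estimates that are uniform over the following class.

**Definition 1.3.** A closed connected Riemannian manifold $(M^n,g)$, $n\ge3$, is a **$Y$-slice** if $g=g(0)$ for a smooth Ricci flow on $M\times[-100,0]$ whose Perelman entropy satisfies $\mu(g(-100),\tau)\ge-Y$ for $0<\tau\le200$.

After one rescaling, all time slices of a closed Ricci flow near its first singular time are $Y$-slices for a common $Y$. The curvature radius $r_{\rm Rm}(x)$ of a $Y$-slice is the supremum of those $r$ for which $|\mathrm{Rm}|\le r^{-2}$ on $B_g(x,r)\times([-r^2,0]\cap[-100,0])$. We set $\bar r=\min\{1,r_{\rm Rm}\}$.

**Theorem 1.4 (Necks at every scale).** *For $4\le n\le7$ and $Y>0$ there are $\theta,r_0\in(0,1)$ with the following property. For every $Y$-slice and every $r\in(0,r_0]$, there is a compact smooth domain $\Omega$ with*
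$$\{r_{\rm Rm}\le\theta r\}\subset\Omega\subset\{r_{\rm Rm}\le r\}$$
*that carries a metric of positive scalar curvature which is a product near $\partial\Omega$.*

The remaining results hold in every dimension $n\ge3$. For a fixed $a>0$, set
$$L=-a\Delta+R+n .$$

**Theorem 1.5 (Spectral pinching).** *Let $0<\gamma<2$. Every $Y$-slice carries a smooth function $v>0$ such that*
$$C^{-1}\bar r^{-\gamma}\le v\le C\bar r^{-\gamma},\qquad |\nabla v|\le C\bar r^{-1}v,\qquad Lv\ge C^{-1}\bar r^{-2}v,$$
*where $C=C(n,Y,a,\gamma)$. Consequently, for all $\varphi\in H^1(M)$,*
$$\int_M|\mathrm{Rm}|\,\varphi^2\le\int_M\bar r^{-2}\varphi^2\le C(n,Y,a)\int_M\big(a|\nabla\varphi|^2+(R+n)\varphi^2\big).\tag{1.1}$$

In dimension three, the Hamilton–Ivey estimate bounds $|\mathrm{Rm}|$ pointwise in terms of $R$. In high dimensions this fails even along a single closed flow [OA]. Inequality (1.1) says that the bound survives as an inequality of quadratic forms.

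Let $B(x,r)$ denote the ball in a $Y$-slice with respect to the spacetime distance $d^*$ of [FL1].

**Theorem 1.6 (Codimension four on a time slice).** *Let $0<r\le1$, and let $u\ge0$ be smooth with $Lu\le0$ on $B(x,2r)$. Then for all $\theta,\epsilon\in(0,1)$,*
$$\int_{B(x,r)\cap\{\bar r\le\theta r\}}u\le C(n,Y,a,\epsilon)\,\theta^{4-\epsilon}\int_{B(x,2r)}u .$$

Without the weight $u$, the exponent is $2-\epsilon$ [FL1, Theorem 1.12], and $S^2\times T^{n-2}$ shows that it cannot exceed $2$. Our construction of necks uses the improved exponent.

We also obtain a convergence theorem for time slices in all dimensions.

**Corollary 1.7.** *As $t\nearrow0$, the $k$-th eigenvalue of $-4\Delta+R$ on $(M,g(t))$ converges to the $k$-th Dirichlet min-max value of $-4\Delta+R$ on $(\mathcal R_0,g(0))$. If $\mathcal R_0=\emptyset$, then the first eigenvalue is at least $c/|t|$ near $t=0$ for some $c>0$, and $M$ admits a metric of positive scalar curvature.*

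We do not construct a Ricci flow with surgery for all time. Theorem 1.1 provides one surgery, and we do not show that successive surgeries cannot accumulate; see Section 8.

Several ingredients come from earlier work. The iteration in Section 3 is a weighted form of the quantitative stratification of Cheeger and Naber [CN]. The relation between thin sets, superharmonic barriers and Hardy inequalities goes back to Ancona [An] and Aikawa [Ai]. Conformal deformations near small sets appear in [SY] and, recently, in [BW]. The hypersurfaces are Gromov's $\mu$-bubbles [Gr]. Inserting collars and capping by orbifolds follow Mantoulidis–Schoen [MS] and Bamler–Li–Mantoulidis [BLM], where the hypersurface is minimal.

### Organization of the paper

Section 2 collects the results that we use. Theorem 1.6 is proved in Section 3 and Theorem 1.5 in Section 4. Section 5 constructs the hypersurfaces. Section 6 inserts the necks and proves Theorem 1.4. Section 7 proves Theorem 1.1 and the two corollaries. Section 8 describes what remains open.

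## 2 Preliminaries

In Sections 2–6, $(M,g)$ is a $Y$-slice. Positive constants $c,C$ depend only on $n,Y,a$ and on any exponents that have been fixed. We write $A\approx B$ if $cA\le B\le CA$.

### Estimates on a time slice

The flow in Definition 1.3 belongs to the class $\mathcal M(n,Y,100)$ of [FL1], where we take $\sigma=1/100$. In particular, the Nash entropy $\mathcal N_x(\tau)$ based at $(x,0)$ is nonincreasing in $\tau\in(0,100]$ and takes values in $[-Y,0]$. Set $D(x,y)=d^*((x,0),(y,0))$. We write $B(E,r)$ for the $r$-neighborhood of a set $E$ with respect to $D$, and $|E|$ for its $g$-volume.

**Proposition 2.1.** *The following hold for $0<s\le r\le5$.*

*(i) $D$ is a metric, $D\le d_g$, and $r_{\rm Rm}$ is $C$-Lipschitz with respect to $D$.*

*(ii) $|B(x,r)|\le Cr^n$, and an $s$-separated subset of $B(x,r)$ has at most $C(r/s)^{n+2}$ points.*

*(iii) $|B(x,r)\cap\{r_{\rm Rm}<\theta r\}|\le C\theta r^n$ for $\theta\in(0,1)$.*

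*(iv) If $\mathcal N_x(r^2)\ge-\epsilon_n$, then $r_{\rm Rm}(x)\ge\epsilon_nr$, where $\epsilon_n>0$ is dimensional.*

These follow, in order, from Propositions 3.9 and 3.18, Proposition 3.14, Theorem 1.12(b), and Theorem 2.11 of [FL1].

By noncollapsing and Shi's estimates, $g$ has bounded geometry at scale $\bar r$. Using (i) and a partition of unity, we fix a smooth function $\rho$ with
$$c\bar r\le\rho\le\bar r,\qquad|\nabla^k\rho|\le C_k\rho^{1-k}.\tag{2.1}$$

The maximum principle gives $R\ge-n/200$, so $P:=R+n\ge1$. Perelman's monotonicity gives $\mu(g,\tau)\ge-Y$ for $\tau\le100$. This implies the Sobolev inequality [Zh, Ye]
$$\|\varphi\|^2_{L^{2n/(n-2)}}\le C\int_M\big(|\nabla\varphi|^2+P\varphi^2\big).\tag{2.2}$$

**Lemma 2.2.** *If $u\ge0$ and $Lu\le0$ on $B(x,2r)$, then*
$$\sup_{B(x,r)}u\le Cr^{-n}\int_{B(x,2r)}u .$$

*Proof.* Let $\eta$ be Lipschitz with compact support in $B(x,2r)$. Testing with $\eta^2u^{p-1}$ gives, uniformly in $p\ge2$,
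$$\int\big(|\nabla(\eta u^{p/2})|^2+P\eta^2u^p\big)\le C\int|\nabla\eta|^2u^p .$$
Since $|\nabla D(x,\cdot)|\le1$, we may take $\eta$ to be a function of $D(x,\cdot)$. Moser iteration with (2.2) then gives
$$\sup_{B(x,s)}u\le C(s'-s)^{-n/2}\|u\|_{L^2(B(x,s'))}\qquad (s<s'<2r).$$
The usual interpolation over the radii replaces the $L^2$ norm by the $L^1$ norm. ∎

### Ricci shrinker spaces

Take a sequence of $Y$-slices with points $y_i$ and scales $r_i\to0$, and rescale the corresponding flows parabolically by $r_i^{-1}$. A subsequence, based at $(y_i,0)$, converges in the pointed Gromov–Hausdorff sense to a noncollapsed Ricci flow limit space $(Z,d_Z,z,\mathfrak t)$ over $(-\infty,0]$ [FL1, Theorem 3.20, Remark 3.22]. Denote its regular part by $\mathcal R^Z$. We use the following facts, with numbers referring to [FL1].

**(Z1)** Closed bounded sets are compact, and $|\mathfrak t(x)-\mathfrak t(y)|\le d_Z(x,y)^2$. Nash entropies converge along convergent sequences of points (Lemma 7.2). A limit of points with rescaled curvature radius bounded below lies in $\mathcal R^Z$, which is a smooth Ricci flow spacetime (Definition 5.1, Theorem 5.2).

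**(Z2)** A ball of radius $\delta$ has spacetime volume at least $c\delta^{n+2}$ (Proposition 5.35). The singular set has Minkowski dimension at most $n-2$ (Theorem 1.13). Thus the $\delta$-neighborhood of any bounded part of it has volume $o(\delta^3)$.

If $\mathcal N_z$ is constant, $Z$ is called a Ricci shrinker space, and two further facts hold.

**(Z3)** The slice $\mathcal R^Z_{-1}$ is connected and satisfies $\mathrm{Ric}+\nabla^2f_z=g/2$, where $f_z$ is the potential of the conjugate heat kernel at $z$. Its Riemannian distance is the restriction of a complete extended metric on $Z_{-1}$. There is a flow $\psi^s$ on $Z$ that preserves $\mathcal R^Z_{(-\infty,0)}$, multiplies time and the Riemannian metric by $e^{-s}$, and multiplies $d_Z$ by $e^{-s/2}$ (Theorems 1.7 and 1.9).

**(Z4)** Let $k$ be maximal such that $\mathcal R^Z_{-1}$ splits off $\mathbb R^k$. There is a time-preserving isometric action $\phi^s$ of $\mathbb R^k$ on $Z$ that preserves $\mathcal R^Z_{(-\infty,0)}$ and satisfies
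$$c(n)|s|\le d_Z(x,\phi^sx)\le|s|$$
(Proposition 8.4, Lemma 8.5). The points of $Z_0$ with constant Nash entropy form the orbit of $z$ (Lemma D.3, Propositions D.7 and D.8). The static case of that appendix does not arise, because $Z$ has no positive times.

## 3 Codimension four on a time slice

We first show that a singular shrinker with many Euclidean directions leaves no regular point at time zero.

**Lemma 3.1.** *Let $Z$ be a Ricci shrinker space as above, with $\mathcal N_z<0$ and $k\ge n-3$. Then $Z_0$ contains no regular point.*

*Proof.* We claim that $Z_{-1}=\mathcal R^Z_{-1}$. Suppose that $q\in Z_{-1}$ is singular. For small $\delta>0$, consider the points
$$\psi^{j\delta^2}\phi^{\delta m}(q),\qquad j\in\mathbb Z\cap[0,\delta^{-2}],\quad m\in\mathbb Z^{n-3},\quad |m|\le\delta^{-1}.$$
They are singular and lie in a fixed bounded set. Points with different $j$ are $c\delta$-separated by (Z1). Distinct points with the same $j$ are $c\delta$-separated by (Z3) and (Z4). There are at least $c\delta^{1-n}$ such points, so their $\delta$-neighborhood has volume at least $c\delta^3$. This contradicts (Z2) and proves the claim.

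By (Z3), $\mathcal R^Z_{-1}=\mathbb R^{n-3}\times F$ for a smooth complete three-dimensional shrinker $F$. Such an $F$ is $\mathbb R^3$ or a finite quotient of the round $S^3$ or $S^2\times\mathbb R$ [CCZ]. The first case would give $\mathcal N_z=0$. In the other cases $R\ge1/|t|$ on all of $\mathcal R^Z_t$ for every $t<0$. A regular point at time $0$ would have a backward neighborhood of bounded curvature, so no such point exists. ∎

**Lemma 3.2.** *There is $C_0=C_0(n,Y)$ such that, for each $\lambda\in(0,1]$, the following holds for some $\eta=\eta(n,Y,\lambda)\in(0,1/4]$. Let $r\le\eta$, and let $E\subset B(x,r)$ consist of points $y$ with $\bar r(y)\le\eta r$ and*
$$\mathcal N_y(\eta r^2)-\mathcal N_y(\eta^{-1}r^2)\le\eta.\tag{3.1}$$
*Then $|B(E,\lambda r)|\le C_0\lambda^4r^n$.*

*Proof.* The constant $C_0$ is specified in the first case below. Suppose that there are counterexamples $E_i$ for a fixed $\lambda$, with $\eta_i\to0$. Choose $y_i\in E_i$, rescale by $r_i^{-1}$, and pass to a limit $(Z,z)$.

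By (3.1) and (Z1), every limit point of the sets $E_i$, including $z$, has constant Nash entropy. Proposition 2.1(iv) gives $\mathcal N_z\le-\epsilon_n$. Let $k$ be as in (Z4).

Suppose first that $k\le n-4$. All limit points of the $E_i$ lie in $\{\phi^s(z):|s|\le C(n)\}$, which is covered by $C(n)\lambda^{-k}$ balls of radius $\lambda$. For large $i$, the rescaled set $B(E_i,\lambda)$ is therefore covered by the same number of balls of radius $4\lambda$. By Proposition 2.1(ii), its volume is at most $C\lambda^{n-k}\le C\lambda^4$. Taking $C_0$ to be this constant gives a contradiction.

Suppose next that $k\ge n-3$. By Lemma 3.1 and (Z1), the rescaled curvature radius tends to zero uniformly on $B(y_i,3)$. Proposition 2.1(iii) then gives $|B(y_i,3)|\to0$. This ball contains $B(E_i,\lambda)$, which is again a contradiction. ∎

In the second case the set $E$ need not lie near a set of codimension four. The whole ball has small volume instead, and Lemma 2.2 converts this into decay of $u$.

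*Proof of Theorem 1.6.* Let $\lambda\le1/4$ be chosen below, and let $\eta$ be the constant of Lemma 3.2 for $4\lambda$. We may assume that $\theta\le\eta^2$. Set
$$S=B(x,r)\cap\{\bar r\le\theta r\},\qquad r_j=\lambda^j\eta r,$$
and let $m$ be the largest integer with $\eta^2\lambda^m\ge\theta$. Then $\bar r\le\eta r_j$ on $S$ for $0\le j\le m$.

For $y\in S$, let $J(y)$ be the set of $j\in\{0,\dots,m-1\}$ for which (3.1) fails at scale $r_j$. The function $\mathcal N_y$ is monotone with values in $[-Y,0]$, and the intervals $[\eta r_j^2,\eta^{-1}r_j^2]$ have overlap bounded in terms of $\eta$ and $\lambda$. Hence $\#J(y)\le\ell=\ell(n,Y,\lambda)$. Thus $S$ is the union of at most $(m+1)^\ell$ sets $S_J=\{y\in S:J(y)=J\}$.

Fix $J$ and put
$$I_j=\int_{B(S_J,4r_j)}u .$$
These neighborhoods lie in $B(x,2r)$, and $I_{j+1}\le I_j$.

Suppose that $j\notin J$. Choose a maximal $r_j$-separated subset $\{y_\alpha\}$ of $S_J$, and set $E_\alpha=S_J\cap B(y_\alpha,r_j)$. The sets $B(E_\alpha,4r_{j+1})\subset B(y_\alpha,2r_j)$ cover $B(S_J,4r_{j+1})$. Lemmas 3.2 and 2.2 give
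$$I_{j+1}\le\sum_\alpha C_0(4\lambda)^4r_j^n\sup_{B(y_\alpha,2r_j)}u\le C\lambda^4\sum_\alpha\int_{B(y_\alpha,4r_j)}u\le C_1\lambda^4I_j .$$
The last step uses the bounded overlap given by Proposition 2.1(ii). The constant $C_1$ is independent of $\lambda$, so we may fix $\lambda$ with $C_1\lambda^{\epsilon/2}\le1$.

Iterating and summing over $J$, we obtain
$$\int_Su\le(m+1)^\ell\lambda^{(4-\epsilon/2)(m-\ell)}\int_{B(x,2r)}u\le C\theta^{4-\epsilon}\int_{B(x,2r)}u,$$
since $\lambda^m\le C\theta$ and $(m+1)^\ell\lambda^{\epsilon m/2}\le C$. ∎

Summing over dyadic values of $\theta$ gives, for the same $u$ and every $0\le p<4$,
$$\int_{B(x,r)}\rho^{-p}u\le Cr^{-p}\int_{B(x,2r)}u.\tag{3.2}$$

## 4 Supersolutions and spectral pinching

*Proof of Theorem 1.5.* Since $P\ge1$, the operator $L$ is invertible and has a positive Green's function. Define $v$ by
$$Lv=\rho^{-2-\gamma}.$$
It suffices to prove that $v\approx\rho^{-\gamma}$. The lower bound on $Lv/v$ is then immediate, and the gradient bound follows from interior estimates at scale $\rho$. Fix $x\in M$.

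*Lower bound.* Choose a bump function $\beta$ supported in $B_g(x,c\rho(x))$ with $\beta(x)=1$ and $L\beta\le C\rho(x)^{-2}$. The maximum principle gives $v\ge c\rho(x)^{-\gamma}\beta$.

*Upper bound.* Let $G$ be the Green's function with pole $x$, so that $v(x)=\int_MG\rho^{-2-\gamma}$. From $L1=P\ge1$ we get $\int_MG\le1$.

Testing the equation for $G$ with $\min\{G,b\}$ and applying (2.2) gives
$$b^2\,|\{G>b\}|^{(n-2)/n}\le Cb\qquad(b>0).$$
Hence $\int_EG\le C|E|^{2/n}$ for every measurable set $E$. By Proposition 2.1(ii),
$$\int_{B(x,s)}G\le Cs^2\qquad(s\le5).\tag{4.1}$$

We split the integral for $v(x)$ according to the distance $D(x,\cdot)$.

On $B(x,c\rho(x))$ we have $\rho\approx\rho(x)$ by Proposition 2.1(i). By (4.1), this ball contributes at most $C\rho(x)^{-\gamma}$.

Next let $s$ be dyadic with $c\rho(x)/2\le s\le1/2$. Cover $\{s\le D(x,\cdot)<2s\}$ by at most $C$ balls of radius $s/4$ centered in this set. The doubled balls avoid $x$, so $LG=0$ on them. By (3.2) with $p=2+\gamma$ and (4.1), the annulus contributes at most
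$$Cs^{-2-\gamma}\int_{B(x,3s)}G\le Cs^{-\gamma}.$$
Since $\gamma>0$, these contributions sum to at most $C\rho(x)^{-\gamma}$.

Finally, cover $\{D(x,\cdot)\ge1\}$ by balls of radius $1/4$ centered in this set, whose doubles have bounded overlap. By (3.2), it contributes at most $C\int_MG\le C$. Altogether $v(x)\le C\rho(x)^{-\gamma}$.

Inequality (1.1) follows by taking $\gamma=1$ in the identity
$$\int_M\big(a|\nabla\varphi|^2+P\varphi^2\big)=\int_M\frac{Lv}{v}\varphi^2+a\int_Mv^2|\nabla(\varphi/v)|^2.\qquad∎$$

## 5 Construction of the hypersurfaces

In Sections 5 and 6 we assume that $4\le n\le7$ and take
$$a=\frac{4(n-1)}{n-2},\qquad\mathcal L_g=-a\Delta_g+R_g .$$
Thus $U^{4/(n-2)}g$ has scalar curvature $U^{-(n+2)/(n-2)}\mathcal L_gU$.

Let $v_0$ and $v_1$ be the functions of Theorem 1.5 for $\gamma=1/4$ and $\gamma=7/4$. Set
$$w=\sqrt{v_0v_1}\approx\rho^{-1},\qquad\tilde g=w^{4/(n-2)}g.$$
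A direct computation gives
$$\frac{\mathcal L_gw}{w}=\frac12\Big(\frac{\mathcal L_gv_0}{v_0}+\frac{\mathcal L_gv_1}{v_1}\Big)+\frac a4\Big|\nabla\log\frac{v_1}{v_0}\Big|^2\ge c_0\rho^{-2}-n+\frac a4\Big|\nabla\log\frac{v_1}{v_0}\Big|^2,\tag{5.1}$$
where $c_0=c_0(n,Y)>0$. Fix $r_*\in(0,1)$ with $c_0r_*^{-2}\ge2(n+1)$.

We recall the existence theorem for $\mu$-bubbles [Gr, Zhu, CL]. Consider a compact Riemannian manifold of dimension at most seven with boundary $\partial_+\sqcup\partial_-$, both parts nonempty. Let $h$ be smooth in the interior and tend to $\pm\infty$ at $\partial_\pm$. Then there is a region containing $\partial_+$ and avoiding $\partial_-$, bounded by a smooth closed interior hypersurface $\Sigma$. With respect to its outward normal $\nu$, the mean curvature is $H=h$, and
$$\int_\Sigma|\nabla\varphi|^2\ge\int_\Sigma\big(|\mathrm{II}|^2+\mathrm{Ric}(\nu,\nu)+\partial_\nu h\big)\varphi^2\qquad(\varphi\in C^\infty(\Sigma)).$$
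The Gauss equation and $|\mathrm{II}|^2\ge H^2/(n-1)$ turn this into
$$\int_\Sigma\big(2|\nabla\varphi|^2+R_\Sigma\varphi^2\big)\ge\int_\Sigma\Big(R+\frac n{n-1}h^2-2|\nabla h|\Big)\varphi^2.\tag{5.2}$$

To insert a neck we need the right side of (5.2) to dominate a specific multiple of $H^2$.

**Proposition 5.1.** *There is $\theta=\theta(n,Y)>0$ such that for every $r\in(0,r_*]$ there is a compact smooth domain $\Omega$ with*
$$\{\rho\le\theta r\}\subset\Omega\subset\{\rho<r\}$$
*whose boundary $\Sigma$ satisfies, with respect to $\tilde g$ and for some $c_1>0$,*
$$\int_\Sigma\big(2|\nabla\varphi|^2+R_\Sigma\varphi^2\big)\ge\int_\Sigma\Big(\frac4aH^2+c_1\Big)\varphi^2\qquad(\varphi\in C^\infty(\Sigma)).\tag{5.3}$$

*Proof.* Let $s>0$ be chosen at the end, and put
$$y=\tfrac12\log\big(s^{3/2}v_1/v_0\big),\qquad\kappa=\frac{n-4}{n-2}\in\Big[0,\frac35\Big].$$
Then $e^y\approx(s/\rho)^{3/4}$. The assertion is unchanged by a constant rescaling of $\tilde g$, so in this proof we compute with $s^{-2\kappa}\tilde g$. The length $\rho$ becomes
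$$\tilde\rho:=s^{-\kappa}w^{2/(n-2)}\rho\approx(\rho/s)^\kappa\approx e^{-4\kappa y/3}.$$
By Theorem 1.5 and (5.1), on $\{\rho\le r_*\}$ we have
$$ce^{-4|y|/5}\le\tilde\rho\le Ce^{4|y|/5},\qquad|\nabla y|\le C\tilde\rho^{-1},\qquad R\ge\tfrac12c_0\tilde\rho^{-2}+a|\nabla y|^2.\tag{5.4}$$

For constants $0<\delta\le1$ and $\Lambda\ge3$, define
$$h=\Lambda\tan\Big(\frac{\delta\sinh y}{\Lambda}\Big)\quad\text{on }\{|y|<y_1\},\qquad\text{where }\ \delta\sinh y_1=\frac{\pi\Lambda}2 .$$
Since $|h|\ge\delta|\sinh y|$ and $\cosh y=|\sinh y|+e^{-|y|}$,
$$\frac{dh}{dy}=\Big(1+\frac{h^2}{\Lambda^2}\Big)\delta\cosh y\le|h|+\delta e^{-|y|}+\frac{\delta\cosh y}{\Lambda^2}h^2 .$$
We estimate the three corresponding terms in $2|\nabla h|$. First,
$$2|h||\nabla y|\le a|\nabla y|^2+a^{-1}h^2.$$
Second, (5.4) allows us to fix $\delta=\delta(n,Y)$ so that
$$2\delta e^{-|y|}|\nabla y|\le C\delta\tilde\rho^{-2}\le\tfrac14c_0\tilde\rho^{-2}.$$
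Third, on $\{|y|<y_1\}$ we have $\delta\cosh y\le2\Lambda$ and $e^{|y|}\le4\Lambda/\delta$. For $\Lambda\ge\Lambda_0(n,Y)$ it follows that
$$\frac{2\delta\cosh y}{\Lambda^2}|\nabla y|\le C\delta^{-4/5}\Lambda^{-1/5}\le\frac18 .$$
Because $n\le7$,
$$\frac n{n-1}-\frac1a-\frac4a=\frac{10-n}{4(n-1)}\ge\frac18 .$$
Combining these estimates, we obtain
$$R+\frac n{n-1}h^2-2|\nabla h|\ge\frac4ah^2+\frac14c_0\tilde\rho^{-2}\qquad\text{on }\{|y|<y_1\}\cap\{\rho\le r_*\}.\tag{5.5}$$

For some $A=A(n,Y)$ and all $\Lambda\in[\Lambda_0,2\Lambda_0]$,
$$\{\rho\le s/A\}\subset\{y\ge y_1\},\qquad\{y\ge-y_1\}\subset\{\rho<As\}.$$
Take $s=r/A$ and $\theta=A^{-2}$. By Sard's theorem, choose $\Lambda$ in this interval so that $\pm y_1$ are regular values of $y$.

We now define $\Omega$. It contains $\{y\ge y_1\}$ and avoids $\{y\le-y_1\}$. In each component of $\{|y|\le y_1\}$ that meets both levels $\pm y_1$, take a $\mu$-bubble for $h$. Include any other component in $\Omega$ exactly when it does not meet the level $-y_1$. Then (5.2) and (5.5) give (5.3). ∎

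The conformal Laplacian of $\Sigma$ has leading coefficient $4(n-2)/(n-3)>2$. By (5.3), the induced metric $g_\Sigma=\tilde g|_\Sigma$ is therefore conformal to a metric of positive scalar curvature.

## 6 Insertion of the necks

Fix scales $r,r_1$ with $12r\le r_1\le r_*/2$. Let $\Omega$ and $\Sigma$ be given by Proposition 5.1, and let $N=\overline{M\setminus\Omega}$.

### A positive quadratic form

Cut $M$ along $\Sigma$ to obtain $M^\circ=N\sqcup\Omega$. Its boundary $\partial M^\circ$ consists of two copies of $\Sigma$. Attach to each copy a half-cylinder $(\Sigma\times[0,\infty),g_\Sigma+d\xi^2)$. Call the union of the half-cylinders $\mathcal C$, and let
$$X=(M^\circ,\tilde g)\cup\mathcal C.$$
Let $H$ be the mean curvature of $\partial M^\circ$ with respect to its outward normal $\nu$.

Choose a smooth function $q=q(\rho)$ with values in $[-1,n]$, equal to $-1$ on $\{\rho\le r_1\}$ and to $n$ on $\{\rho\ge2r_1\}$. By (5.1) and the choice of $r_*$,
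$$\frac{\mathcal L_gw}{w}+q\ge\tfrac12c_0\rho^{-2}\quad\text{on }M.\tag{6.1}$$
Set $\tilde q=w^{-4/(n-2)}q$ on $M^\circ$ and $\tilde q=-c_1/4$ on $\mathcal C$. For $\Phi\in H^1(X)$ define, using the metric of $X$ on each piece,
$$Q(\Phi)=\int_X\big(a|\nabla\Phi|^2+(R+\tilde q)\Phi^2\big)+2\int_{\partial M^\circ}H\Phi^2 .$$

**Lemma 6.1.** *For all $\Phi\in H^1(X)$,*
$$Q(\Phi)\ge\frac{c_0}2\int_{M^\circ}\rho^{-2}(w\Phi)^2\,dV_g+\frac{c_1}4\int_{\mathcal C}\Phi^2 .$$

*Proof.* Consider the operator $\mathcal A=-a\Delta_\Sigma+R_\Sigma-c_1/2$. By (5.3), $\mathcal A\ge4H^2/a$ as quadratic forms. The square root is operator monotone, so
$$\sqrt a\,\mathcal A^{1/2}\ge2|H|.$$
For $b\ge0$ and $\varphi\in H^1([0,\infty))$ we have $\int_0^\infty(a\varphi'^2+b\varphi^2)\ge\sqrt{ab}\,\varphi(0)^2$. Expanding in eigenfunctions of $\mathcal A$, we find on each half-cylinder that
$$\int\Big(a|\nabla\Phi|^2+\big(R_\Sigma-\tfrac{c_1}2\big)\Phi^2\Big)\ge\sqrt a\,\big\|\mathcal A^{1/4}\Phi|_{\xi=0}\big\|_{L^2}^2\ge2\int_{\{\xi=0\}}|H|\Phi^2 .$$
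This absorbs the boundary term of $Q$, whatever its sign. On $M^\circ$ we discard the gradient term and apply (6.1) to the identity
$$(R_{\tilde g}+\tilde q)\Phi^2\,dV_{\tilde g}=\Big(\frac{\mathcal L_gw}{w}+q\Big)(w\Phi)^2\,dV_g.\qquad∎$$

Together with the trace inequality, Lemma 6.1 shows that $Q$ is coercive on $H^1(X)$.

### The conformal factor

Choose cutoff functions $\chi,\zeta$ of $\rho$, with values in $[0,1]$, such that

- $\chi=0$ on $\{\rho\le r\}$, $\chi=1$ on $\{\rho\ge2r\}$, and $|\Delta_g\chi|\le Cr^{-2}$;
- $\zeta=1$ on $\{\rho\le r_1/2\}$ and $\zeta=0$ on $\{\rho\ge r_1\}$.

Since $R_g\ge-n$, we can also choose a smooth function $f$ supported in $\{\rho\le3r\}$ such that
$$0\le f\le Cr^{-2},\qquad f>\max\{0,-\mathcal L_g\chi\}\ \text{ on }\{\rho\le2r\}.$$

Let $\Phi$ be the unique minimizer in $H^1(X)$ of
$$Q(\Phi)-2\int_{M^\circ}fw\Phi\,dV_g.$$
Comparison with $|\Phi|$ shows that $\Phi\ge0$. By elliptic regularity for transmission problems, $\Phi$ is continuous on $X$ and smooth up to the boundary on each piece. With $u=w\Phi$ on $M^\circ$, it satisfies
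$$\begin{aligned}(\mathcal L_g+q)u&=f&&\text{on }M^\circ,\\ \mathcal L\Phi&=\tfrac{c_1}4\Phi&&\text{on }\mathcal C,\\ a(\partial_\nu\Phi-\partial_\xi\Phi)+2H\Phi&=0&&\text{on }\partial M^\circ.\end{aligned}\tag{6.2}$$
By the strong maximum principle and the Hopf lemma, $\Phi>0$ on every component of $X$ that meets $\{f>0\}$. These components contain $\mathcal C$ and $\{\rho\le2r\}$. Since $\Phi\in L^2$, interior estimates show that $\Phi\to0$ with all derivatives as $\xi\to\infty$.

On $M^\circ$ define
$$U=\chi+\zeta u>0,\qquad g'=U^{4/(n-2)}g.$$
On $\{\rho\le r_1/2\}$ we have $\mathcal L_gU=\mathcal L_g\chi+f+u$. Therefore
$$\begin{aligned}&R_{g'}>0&&\text{on }\{\rho\le2r\},\\ &U\ge1\ \text{ and }\ R_{g'}\ge U^{-\frac{n+2}{n-2}}R_g&&\text{on }\{2r\le\rho\le r_1/2\},\\ &U=1+\zeta u&&\text{on }\{\rho\ge r_1/2\}.\end{aligned}\tag{6.3}$$

We will use the following gluing theorem [BH]. Suppose that two manifolds have isometric compact boundaries, positive scalar curvature near them, and outward mean curvatures with nonnegative sum. Then the glued metric can be smoothed in an arbitrarily small neighborhood of the common boundary, keeping the scalar curvature positive there.

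**Lemma 6.2.** *Let $O\subset\{\rho<r\}$ be a tubular neighborhood of $\Sigma$. There is a smooth metric $\hat g$ on $M$ that equals $g'$ outside $O$, has positive scalar curvature on $O$, and is a product near $\Sigma$.*

*Proof.* Near $\partial M^\circ$ we have $g'=\Phi^{4/(n-2)}\tilde g$. Extend $g'$ over $\mathcal C$ by $\Phi^{4/(n-2)}(g_\Sigma+d\xi^2)$. By (6.2), this extension has positive scalar curvature.

The conformal change replaces $H$ by $\Phi^{-n/(n-2)}(H\Phi+\frac a2\partial_\nu\Phi)$. Thus the last line of (6.2) says that the new mean curvatures on the two sides of each interface sum to zero. We smooth the interfaces by the gluing theorem.

It remains to make the ends products. Choose a smooth $\omega>0$ on $\Sigma$ with $(-a\Delta_\Sigma+R_\Sigma)\omega>0$, by taking a first eigenfunction on each component. Let $\eta(\xi)\ge0$ be smooth, zero on the smoothing region, and equal to $1$ for large $\xi$. For small $\delta>0$, the function $\Phi+\delta\eta\omega$ still satisfies $\mathcal L(\Phi+\delta\eta\omega)>0$.

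Since $\Phi\to0$ in $C^2$, we can cut off the summand $\Phi$ at large $\xi$ and keep this inequality. Both half-cylinders now end in the same metric $e^{2\alpha_0}(g_\Sigma+d\xi^2)$ of positive scalar curvature, with $\alpha_0\in C^\infty(\Sigma)$.

For $\alpha,\beta\in C^\infty(\Sigma)$, the scalar curvature of $e^{2\alpha}g_\Sigma+e^{2\beta}d\xi^2$ is $e^{-2\alpha}$ times
$$R_\Sigma-2(n-2)\Delta\alpha-2\Delta\beta-\Big[(n-2)(n-3)|\nabla\alpha|^2+2(n-3)\langle\nabla\alpha,\nabla\beta\rangle+2|\nabla\beta|^2\Big].$$
The bracket is a nonnegative quadratic form, so this expression is concave in $(\alpha,\beta)$. It is positive at $(\alpha_0,\alpha_0)$. It is also positive at $(\alpha_1,0)$, where $e^{2\alpha_1}g_\Sigma$ has positive scalar curvature. Hence it is uniformly positive on the segment joining these two pairs.

Traversing this segment sufficiently slowly in $\xi$ keeps the scalar curvature positive, since the additional terms involve $\xi$-derivatives of $\alpha$ and $\beta$. Both ends now carry the product metric $e^{2\alpha_1}g_\Sigma+d\xi^2$.

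Truncate the ends and glue them together. The result is $M$ with a collar inserted along $\Sigma$. We identify it with $M$ by a diffeomorphism that is the identity outside $O$ and takes the gluing hypersurface to $\Sigma$. ∎

*Proof of Theorem 1.4.* Take $r_1=r_*/2$. By (6.3) and Lemma 6.2, the metric $\hat g|_\Omega$ has positive scalar curvature and is a product near the boundary. Proposition 5.1 and (2.1) give the required inclusions, after $r$ and $\theta$ are adjusted by constant factors. ∎

The next estimate controls the change of metric away from the neck.

**Lemma 6.3.** *There is $\sigma_0=\sigma_0(n,Y)\in(0,1)$ such that*
$$\|u\|^2_{C^2(\{\rho\ge r_1/2\})}\le C(n,Y,r_1)\,r^{2\sigma_0-2}\,|\{\rho\le3r\}| .$$

*Proof.* Set $\Theta=\max\{\rho,3r\}^{\sigma_0}$ on $M^\circ$ and $\Theta=(3r)^{\sigma_0}$ on $\mathcal C$. Testing the equation for $\Phi$ with $\Theta^2\Phi$ gives
$$Q(\Theta\Phi)=\int_{M^\circ}\big(f\Theta^2u+a|\nabla\Theta|_g^2u^2\big)\,dV_g .$$
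By (2.1), $|\nabla\Theta|_g\le C\sigma_0\Theta/\rho$. For small $\sigma_0$, Lemma 6.1 absorbs the gradient term. The Cauchy–Schwarz inequality then yields
$$\int_{M^\circ}\rho^{-2}\Theta^2u^2\,dV_g\le C\int_M\rho^2\Theta^2f^2\,dV_g\le Cr^{2\sigma_0-2}|\{\rho\le3r\}| .$$
On $\{\rho>r_1/4\}$ we have $(\mathcal L_g+q)u=0$, and the geometry is bounded in terms of $n,Y,r_1$. Interior estimates finish the proof. ∎

## 7 Application: the first singular time

Let $g(t)$, $t\in[-T,0)$, be as in the introduction. After rescaling, we may assume that $T\ge200$. Choose $Y$ with $\mu(g(-T),\tau)\ge-Y$ for $0<\tau\le T+200$. By Perelman's monotonicity, $(M,g(t))$ is a $Y$-slice for every $t\in(-1,0)$. Let $\rho_t$ be its function from (2.1).

We record three facts. First, on each compact subset of $\mathcal R_0$, the functions $\rho_t$ have a positive lower bound independent of $t$.

Second, pseudolocality [FL1, Theorem 2.23] and noncollapsing give
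$$\{\rho_t\ge C\sqrt{|t|}\}\subset\mathcal R_0.\tag{7.1}$$
With Shi's estimates, they also show that $\|g(0)-g(t)\|_{C^2(\{\rho_t\ge s\})}\to0$ as $t\nearrow0$, for each fixed $s>0$.

Third, [FL1, Theorem 9.2] bounds $\int_M r_{\rm Rm}^{-2+\sigma_0}\,dV_{g(t)}$ uniformly in $t$. The two-sided curvature radius used there is no larger than ours, and the volume is bounded. Hence
$$|\{\rho_t\le s\}|_{g(t)}\le C's^{2-\sigma_0},\tag{7.2}$$
where $C'$ depends on the flow but not on $t$ or $s$.

*Proof of Theorem 1.1.* Fix a compact neighborhood $K'\subset\mathcal R_0$ of $K$. Choose $r_1\le r_*/2$ so that $\rho_t\ge2r_1$ on $K'$ for all $t\in(-1,0)$. For $r\le r_1/12$, apply Section 6 to $(M,g(t))$.

The resulting metric $\hat g$ satisfies (b) and (c), and it equals $g(t)$ on $K'\subset N$. By Lemma 6.3 and (7.2),
$$\|u\|_{C^2(\{\rho_t\ge r_1/2\})}\le C''r^{\sigma_0/2},\tag{7.3}$$
with $C''$ independent of $r$ and $t$.

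We examine the three regions in (6.3). On the first, $R_{\hat g}>0$. On the second, $R_{\hat g}\ge\min\{R_{g(t)},0\}$, with $R_{\hat g}>0$ wherever $R_{g(t)}>0$, and
$$(R_{\hat g})_-^{n/2}\,dV_{\hat g}\le U^{-n/2}(R_{g(t)})_-^{n/2}\,dV_{g(t)}\le(R_{g(t)})_-^{n/2}\,dV_{g(t)}.$$
On the third, (7.3) shows that $\hat g-g(t)\to0$ in $C^2$ as $r\to0$, uniformly in $t$.

Since $\min R_{g(t)}\to R_*$ and $\mathrm{Vol}(M,g(t))\to V_0$, we can fix $r$ so small that (d) holds with $\epsilon/2$ for all $t$ sufficiently close to $0$. For $t$ closer still to $0$, (7.1) gives
$$N\subset\{\rho_t\ge\theta r\}\subset\mathcal R_0.$$

Finally, fix a cutoff $\beta$ supported in the interior of $K'$ and equal to $1$ on $K$. Replace $\hat g$ on $K'$ by $\beta g(0)+(1-\beta)g(t)$. This change tends to zero in $C^2$ as $t\nearrow0$. For $t$ sufficiently close to $0$, all of (a)–(d) hold. ∎

*Proof of Corollary 1.2.* Each component of $\Sigma$ is closed, orientable, and has positive scalar curvature. Its stated form follows from Perelman's classification [P2].

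The corresponding orbifold $W$ has a metric of positive scalar curvature that is a product near $\partial W$; see [BLM]. Marques [Ma] proved that any two metrics of positive scalar curvature on a closed orientable three-manifold are joined, up to diffeomorphism, by a path of such metrics. Traversing this path slowly along a collar, we may arrange that the metric on $\partial W$ is $\hat g|_\Sigma$.

Glue one copy of $W$ to $N$ and another to $\Omega$. The scalar curvature is positive on $W$, so both conclusions follow from Theorem 1.1. ∎

*Proof of Corollary 1.7.* Write $\lambda_k(t)$ for the eigenvalues and $\lambda_k(0)$ for the min-max values over $C_c^\infty(\mathcal R_0)$. We set $\lambda_k(0)=\infty$ if $\mathcal R_0=\emptyset$.

If $\mathcal R_0=\emptyset$, then $\rho_t\le C\sqrt{|t|}$ by (7.1). Inequality (1.1) with $a=4$ gives $\lambda_1(t)\ge c/|t|-n$. The conformal Laplacian is then positive for $t$ near $0$, so $M$ admits a metric of positive scalar curvature.

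Suppose that $\mathcal R_0\neq\emptyset$. Local smooth convergence gives $\limsup_{t\nearrow0}\lambda_k(t)\le\lambda_k(0)$. For the reverse inequality, set
$$E_t(\varphi)=\int_M\big(4|\nabla\varphi|^2+(R+n)\varphi^2\big)\,dV_{g(t)}.$$
Given $\epsilon\in(0,1)$, take a logarithmic cutoff $\eta$ of $\rho_t$ that vanishes on $\{\rho_t\le\epsilon e^{-1/\epsilon}\}$, equals $1$ on $\{\rho_t\ge\epsilon\}$, and satisfies $|\nabla\eta|\le C\epsilon/\rho_t$. By (1.1),
$$E_t(\eta\varphi)\le(1+C\epsilon)E_t(\varphi),\qquad\int_M(1-\eta^2)\varphi^2\,dV_{g(t)}\le C\epsilon^2E_t(\varphi).$$

For $t$ near $0$, the support of $\eta$ is a compact subset of $\mathcal R_0$, and $g(t)-g(0)\to0$ in $C^2$ on it. Multiply the span of the first $k$ eigenfunctions by $\eta$ and use it in the min-max formula for $\lambda_k(0)$. Letting $t\nearrow0$ and then $\epsilon\to0$ gives $\lambda_k(0)\le\liminf_{t\nearrow0}\lambda_k(t)$. ∎

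## 8 Further discussions

The Ricci flow can be restarted on the orbifold $N\cup_\Sigma W$ of Corollary 1.2. Two further steps would be needed for a four-dimensional flow with surgery defined for all time, and neither is carried out here. The results of [FL1] used above would have to be extended to orbifolds. More seriously, the entropy would have to stay bounded under repeated surgeries, since the constants in Theorem 1.4 depend on it. Our construction controls the scalar curvature, but it gives no such entropy bound and no bound on the volume of the caps.

The restriction $n\le7$ enters only in Section 5, through the regularity of $\mu$-bubbles and the choice of exponents.
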